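\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{{\bf E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\T}{{\cal T}}
\newcommand{\J}{{\cal J}}
\newcommand{\G}{{\cal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\title{Universality of the Largest Eigenvalues of Gaussian Matrices with General Mean and Covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tracy--Widom law is known for correlated random matrices of mean-field type and, away from mean field, for various matrices with independent entries. We prove it for $N\times N$ Gaussian matrices with general mean and covariance. We assume that the upper edge of the free model is regular, that the covariance map has a spectral gap there, and that no direction in the space of matrices carries a variance larger than $N^{-1/3-\eps}$. The exponent $1/3$ is optimal. As an application we consider the embedded ensembles, which describe $m$ fermions with a random $k$-body interaction. For fixed $m$ and $k$, their largest eigenvalue has Tracy--Widom fluctuations on the usual scale if and only if $k>2m/3$. The proof compares traces of polynomials of high degree with those of a Wigner matrix.
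\end{abstract}

\section{Introduction}

A Hermitian $N\times N$ matrix with jointly Gaussian entries can be written as
\begin{equation}
X=A_0+W,\qquad W=\sum_a g_aA_a ,
\end{equation}
where $A_0,A_a$ are deterministic Hermitian matrices and the $g_a$ are independent standard real Gaussians. The norm of such a matrix is understood to leading order in great generality (\cite{BBvH}, \cite{BKN}). We ask when the largest eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ fluctuate as in the Gaussian Orthogonal or Unitary Ensemble (GOE, GUE).

We write $\tr=N^{-1}\Tr$, and $\|\cdot\|$, $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms. Put
\begin{equation}
\Phi(M)=\sum_aA_aMA_a,\qquad v(X)^2=\sup_{\|M\|_2=1}\sum_a|\Tr A_aM|^2 .
\end{equation}
Thus $v(X)^2$ is the norm of the covariance matrix of the entries. It is of order $1/N$ for GOE and GUE. The constants $\kappa,\gamma,\eps>0$ below do not depend on $N$.

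\subsection{Real Gaussian Matrices}

Here $A_0,A_a$ are real symmetric and $\beta=1$. We assume that there are a number $\lambda_*$ and real positive definite matrices $Z,V$ with the following properties.

\medskip\noindent(i) They solve the equations
\begin{equation}
Z^{-1}+A_0+\Phi(Z)=\lambda_*I,\qquad Z\Phi(V)Z=V,\qquad \tr\bigl((VZ^{-1})^2\bigr)=1 .
\end{equation}

\noindent(ii) The norms of $Z,Z^{-1},V,V^{-1}$ are at most $\kappa$.

\medskip\noindent(iii) Put $U=\Phi(V)=Z^{-1}VZ^{-1}$ and $\T(M)=Z\Phi(M)Z$. For all complex $M$ and all $r\ge0$,
\begin{equation}
\|\T^r(M)-\tr(UM)V\|_2\le\kappa(1-\gamma)^r\|M\|_2 .
\end{equation}

\noindent(iv) $v(X)\le N^{-1/6-\eps}$.

\subsection{Complex Gaussian Matrices}

Here $A_0,A_a,Z,V$ are Hermitian and $\beta=2$. We assume (i)--(iv) and one more condition, which plays the role of $\E x_{ij}^2=0$ for Wigner matrices.

\medskip\noindent(v) Put $\Psi(M)=\sum_aA_aMA_a^t$ and $\widehat\T(M)=Z\Psi(M)Z^t$. For all $M$ and $r\ge0$, $\|\widehat\T^r(M)\|_2\le\kappa(1-\gamma)^r\|M\|_2$.

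\head{Remark 1}
The upper edge of the free model of $X$ is the infimum of $\lambda_{\max}(Z^{-1}+A_0+\Phi(Z))$ over $Z>0$ (Lehner \cite{Le}). Condition (i) is the optimality condition for this problem, and (ii) says that the edge is regular. If $A_0=0$ and $\E X^2=I$, then (i) and (ii) hold with $Z=V=I$ and $\lambda_*=2$, and (iii) is a spectral gap for $\Phi$.
\medskip

We use the following facts about the invariant ensembles. The first is due to Tracy and Widom \cite{TW}. The second follows from the first and the bounds on traces of high powers in \cite{So1}.

\head{Theorem}
{\it Let $X$ be a GOE or GUE matrix with $\E X^2=I$, and $y_i=N^{2/3}(\lambda_i-2)$. The variables $y_1,y_2,\dots$ converge jointly in law to the points ${\mathfrak a}_1>{\mathfrak a}_2>\dots$ of the Airy$_\beta$ process. For all $t_1,\dots,t_k>0$,}
\begin{equation}\label{goe}
\E\prod_{j=1}^k\ \sum_{y_i\le\log N}e^{t_jy_i}\ \longrightarrow\ \E\prod_{j=1}^k\sum_ie^{t_j{\mathfrak a}_i}<\infty .
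\end{equation}

The law $F_\beta$ of ${\mathfrak a}_1$ is the Tracy--Widom law. Soshnikov extended this theorem to Wigner matrices \cite{So1} and to nearly square sample covariance matrices \cite{So2}. He dominated traces of high powers by those of a Wigner matrix and showed that the leading terms do not depend on the ensemble.

Two later developments are closest to our question. Alt, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{AEKS} allow correlated entries. They assume decay of correlations and the mean-field condition $c\tr M\le\Phi(M)\le C\tr M$ for $M\ge0$. Liu and Zou \cite{LZ2}, \cite{LZ3}, following Sodin \cite{Sod}, leave the mean-field setting but need independent entries with a doubly stochastic variance profile. The universality theorem of \cite{LZ2} requires variances $o(N^{-2/3})$, which rules out a shift of the edge. A shift is treated in \cite{LS} for sparse Wigner matrices and in \cite{LZ1} for band matrices. Brailovskaya and van Handel \cite{BvH} point out that even the size of the fluctuations is not understood for general nonhomogeneous matrices.

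Our main result needs no independence, no decay of correlations and no mean-field condition. Put
\begin{equation}
\tau=\tr V,\qquad\sigma=\tr\bigl((VZ^{-1})^3\bigr)\ge1,\qquad\nu=\tau\sigma^{-1/3}N^{2/3}.
\end{equation}

\head{Theorem 1}
{\it Let $X$ satisfy {\rm(i)--(iv)} in the real case or {\rm(i)--(v)} in the complex case. There is a deterministic $\delta$, given by the finite sum \eqref{delta}, with $|\delta|\le v(X)^2(\log N)^C$, such that the variables
\begin{equation}
y_i=\nu(\lambda_i-\lambda_*-\delta),\qquad i=1,2,\dots,
\end{equation}
converge jointly in law to the points of the Airy$_\beta$ process.}

\head{Remark 2}
Here is a family with $A_0\ne0$ and $\E W^2\neq I$ in general. Let $a_0,\dots,a_p$ be fixed real symmetric matrices such that $\phi(x)=\sum_{i\ge1}a_ixa_i>0$ for all nonzero $x\ge0$. Let $W_i$ be independent copies of a centered real Gaussian matrix with $\E W_i^2=I$ that satisfies (iii) and (iv). Then Theorem 1 applies to $a_0\otimes I+\sum a_i\otimes W_i$. Indeed, $\lambda_{\max}(z^{-1}+a_0+\phi(z))$ attains its minimum at some $z>0$. At the minimum there is a nonzero $u\ge0$, supported on the top eigenspace, with $u=z\phi(u)z$. Hence $u>0$, and (i), (ii) hold with $Z=z\otimes I$ and $V$ proportional to $u\otimes I$. Condition (iii) follows from the Perron--Frobenius theorem \cite{EH} for $x\mapsto z\phi(x)z$.
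\medskip

Our second result concerns the embedded ensembles of Mon and French \cite{MF}. Let $\psi_1,\dots,\psi_\ell$ be fermionic annihilation operators and $\psi_I=\prod_{i\in I}\psi_i$. Let $1\le k\le m\le\ell/2$, and let $(h_{IJ})$ be a GOE or GUE matrix indexed by the $k$-subsets of $\{1,\dots,\ell\}$. Define
\begin{equation}
H=\sum_{I,J}h_{IJ}\,\psi_I^*\psi_J
\end{equation}
on the $m$-particle space, which has dimension $N=\binom\ell m$. The matrix $\E H^2$ is scalar, and we let $X$ be the multiple of $H$ with $\E X^2=I$. For $k=m$ this is GOE or GUE. For $k<m$ the entries are strongly correlated, and the law of the largest eigenvalue has been studied numerically (\cite{CBP}; see also \cite{KCV}).

\head{Theorem 2}
{\it Let $X$ be an embedded ensemble and $\ell\to\infty$.

a) If $\binom\ell k\ge N^{1/3+\eps}\binom\ell{m-k}$, there is $c_N\to2$ such that the variables $2N^{2/3}(\lambda_i/c_N-1)$ converge jointly in law to the points of the Airy$_\beta$ process.

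b) Let $m$ and $k$ be fixed. A sequence $c_N>0$ for which $2N^{2/3}(\lambda_1/c_N-1)$ converges in law to $F_\beta$ exists if and only if $3k>2m$.}

\head{Remark 3}
For $m=3$, $k=2$, conditions (i)--(iii) (and (v) if $\beta=2$) hold and $v(X)=O(N^{-1/6})$. So the exponent in (iv) cannot be improved. The same threshold occurs for Erd\H{o}s--R\'enyi graphs \cite{HLY}. We treat only Gaussian matrices and a gap bounded away from zero. Theorem 1 therefore does not contain the results of \cite{AEKS} and \cite{LZ2} on non-Gaussian entries, nor those of \cite{LZ2} on slow mixing.

\head{Remark 4}
The plan of the proof is that of \cite{So2}: bound the traces, compare them with a Wigner matrix, and pass to Laplace transforms. Non-backtracking polynomials and trivalent diagrams come from \cite{Ok}, \cite{FS} and, in Wick form, from \cite{LZ2}. The quadratic pencil in Section 4 is a form of the Ihara--Bass identity (cf.\ \cite{BC}), and tadpoles are renormalized in \cite{LZ1}. The gain from a crossing goes back to \cite{Tr}, \cite{BBvH}. Fock spaces are used for matrix concentration in \cite{BKN}, and we claim no novelty for Lemma 1. Orienting a graph to bound its sum is an idea of \cite{MS}. The main new step is Lemma 4. It controls the sum of the complicated diagrams, which are too numerous to be estimated one at a time.
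\medskip

Section 2 contains the combinatorial estimates and Section 3 the comparison of traces. Theorems 1 and 2 are derived in Sections 4 and 5.

\section{Sums over Pairings}

We may assume that $\eps\le1/10$, and that $\kappa,\gamma$ are also valid for GOE and GUE. Put
$$v=N^{-1/6-\eps},\qquad Z_w=Z-wV,\qquad K=\lceil C_0\log N\rceil,$$
where $C_0$ is such that $(1-\gamma/2)^K\le N^{-200}$. The constants $C,c>0$ may change from line to line, and $N$ is large. In this section they depend only on $\kappa,\gamma,\eps$.

Since $\Phi(I)\le\kappa U$, the maps $\Phi$ and $\Psi$ are bounded in both norms. The positive map $\T$ fixes $V$, so its powers are uniformly bounded with respect to $\|\cdot\|$. The same is then true of the first $K$ powers of
$$\T_{w,w'}(M)=Z_w\Phi(M)Z_{w'},\qquad|w|,|w'|\le1/K .$$

A {\it word} is a row of positions with the matrix $Z_w$ between neighbours. The parameter $w$, $|w|\le1/K$, may depend on the word. In Wick's formula the positions are paired by {\it chords}. One puts $A_a$ at both ends of a chord and sums over $a$.

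Two distinct chords are {\it parallel} if they have the form $\{s,t\}$, $\{s+1,t\pm1\}$, where $s+1$ and $t\pm1$ denote neighbours within a word. A {\it ladder} consists of two disjoint intervals, its {\it strands}, matched in opposite order (type {\it nested}) or in the same order (type {\it twisted}). A single chord counts as nested. A chord cannot be parallel to one chord in the nested way and to another in the twisted way. Hence every pairing splits uniquely into maximal ladders.

An interval of $r$ positions defines the family of matrices
$$Y(\alpha)=A_{a_1}Z_wA_{a_2}\cdots Z_wA_{a_r},\qquad\alpha=(a_1,\dots,a_r).$$
Call a family {\it $s$-bounded} if
\begin{equation}\label{bdd}
\Bigl\|\sum_\alpha YY^*\Bigr\|,\ \Bigl\|\sum_\alpha Y^*Y\Bigr\|\le s^2,\qquad\sum_\alpha|\Tr Y(\alpha)M|^2\le s^2v^2\|M\|_2^2 .
\end{equation}
The last inequality is equivalent to $\|\sum c_\alpha Y(\alpha)\|_2\le sv\|c\|_{\ell^2}$. The property is preserved by transposition and by taking adjoints.

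An interval of length at most $K$ is $C$-bounded. Indeed, $\sum YY^*=\Phi\T_{w,\bar w}^{r-1}(I)$, the sum $\sum Y^*Y$ is similar, and the last inequality follows by summing over $a_1$ first. In the same way an interval of length at most $jK$ is $C^j$-bounded.

Let $b_\alpha,b_\alpha^*$ be bosonic annihilation and creation operators on a Fock space.

\head{Lemma 1}
{\it Let $Y$ be $s$-bounded and $Y'$ be $s'$-bounded. On states with at most $h$ particles the following hold.

a) $\sum Y(\alpha)\otimes b_\alpha$ and $\sum Y(\alpha)\otimes b^*_\alpha$ have norm at most $s\sqrt{1+hv^2}$.

b) For every matrix $B$, $\|\sum Y(\alpha)BY'(\alpha')\otimes b^*_{\alpha'}b_\alpha\|\le ss'hv^2\|B\|$.

c) Let $O$ act on ${\mathbb C}^N$ and on a second Fock space, and let $\Tr_N$ be the partial trace over ${\mathbb C}^N$. Between the states with zero and one $b$-particle, the operators $\sum\Tr_N(Y(\alpha)O)\otimes b^*_\alpha$ and $\sum\Tr_N(Y(\alpha)O)\otimes b_\alpha$ have norm at most $sv\sqrt N\|O\|$.}

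\head{Proof of Lemma 1}
For b), put $f_{\alpha'}=b_{\alpha'}f$ and $g_\alpha=b_\alpha g$. Then $\sum\|f_{\alpha'}\|^2\le h\|f\|^2$, and likewise for $g$. The matrix element between $f$ and $g$ is
$$\sum_{x,y,z=1}^N\Bigl\langle\sum_{\alpha'}\overline{(BY'(\alpha'))_{yz}}\,f_{\alpha'}(x),\ \sum_\alpha Y(\alpha)_{xy}\,g_\alpha(z)\Bigr\rangle .$$
Apply the Cauchy--Schwarz inequality in $(x,y,z)$ and the last bound in \eqref{bdd}.

For a), let $L=\sum Y(\alpha)\otimes b_\alpha^*$. Then $L^*L=\sum Y^*Y+\sum Y(\alpha)^*Y(\alpha')\otimes b^*_{\alpha'}b_\alpha$, and b) applies. For c),
$$\sum_\alpha\|\Tr_N(Y(\alpha)O)f\|^2\le s^2v^2\sum_{x,y}\|O_{xy}f\|^2\le s^2v^2N\|O\|^2\|f\|^2 .$$
The statements about $b_\alpha$ follow by taking adjoints. \done

Now fix $m$ words, which we call {\it segments}. Divide them into $2S$ intervals of length less than $K$, called {\it slots}, and assume $S\le N^{1/3+\eps/2}$. Thus $3Sv^2\le N^{-\eps}$. A {\it pairing of the slots} matches slots of equal length and gives each pair a type. Each segment then becomes a product of matrices. We fix one entry of each product. The {\it value} $\val\pi$ of a pairing $\pi$ is the product of these entries, summed over the indices of the chords.

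A {\it junction} is a pair of neighbouring positions in different slots. It is {\it parallel} for $\pi$ if its positions lie on distinct chords whose other ends are also neighbours. Those other ends then form a second parallel junction, its {\it image}. We call $\pi$ {\it admissible} if

\medskip
(A1) no chord joins two neighbouring positions;

(A2) no junction is parallel;

(A3) no chord belongs to a given list of at most $2m$ forbidden pairs, each formed by end positions of segments.
\medskip

Suppose the slots carry labels, the set of labels has an involution $x\mapsto\bar x$, and a label determines a length and a type. The set of all pairings that match each label $x$ with $\bar x$ is called a {\it class}. A prescribed pair of slots can be enforced by giving it labels used nowhere else. We call such labels {\it private}.

\medskip\noindent{\it Merging.} Condition (A2) is removed by the identity
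\begin{equation}\label{merge}
{\bf 1}\{\pi\text{ obeys (A2)}\}=\sum_\J(-1)^{|\J|/2},
\end{equation}
where $\J$ runs over the sets of parallel junctions of $\pi$ that are closed under taking images. We exchange this sum with the sum over $\pi$. For fixed $\J$, the slots joined by $\J$ merge into {\it runs}, and $\pi$ matches whole runs as ladders. Fix the type of each run, and label the run by this type and the sequence of labels of its slots. The sum over $\pi$ in a class becomes a sum over a class of pairings of runs. There are at most $C^S$ such terms, and the constants in \eqref{bdd} for the runs multiply to at most $C^S$.

\medskip\noindent{\it Signs.} Given a linear order of the slots, give a slot the sign $+$ if its partner comes later and $-$ otherwise. Fix all the signs. Replace a $+$ slot with label $x$ by $\sum Y(\alpha)\otimes b_{x,\alpha}$. Replace a $-$ slot with label $\bar x$ by $\sum Y(\alpha)\otimes b^*_{x,\alpha}$, where $Y$ reads $\alpha$ backwards if the type is nested. The sum over the pairings in the class with these signs is the vacuum expectation of these operators, multiplied in the given order. At most $S$ particles are ever present.

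A {\it peak} is a $+$ slot followed in the same segment by a $-$ slot. The last construction and the next lemma apply equally to runs, and to slots cut into at most three parts.

\head{Lemma 2}
{\it Order the segments arbitrarily, and the slots of each segment from left to right. Fix a class and signs with $P$ peaks. The sum of $\val\pi$ over the corresponding pairings that obey {\rm(A1)} is at most $C^SN^{-\eps P}$ in modulus.}

\head{Proof of Lemma 2}
Two neighbouring slots can be paired only if they form a peak, and different peaks are disjoint. At a peak, write $bb^*$ as $b^*b$ plus the contraction. Lemma 1b) bounds the first term by $CN^{-\eps}$. A nested contraction is excluded by (A1), so we delete it.

For a twisted contraction, cut each of the two slots after its first position. This gives four intervals paired in the pattern $1212$. The middle two form a peak without contraction, so by Lemma 1 the resulting matrix has norm at most $Cv^2$.

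Every other slot has norm at most $C$ by Lemma 1a). Finally, an entry of a segment is an operator on Fock space whose norm is at most the product of these norms. \done

\head{Lemma 3}
{\it If $\pi$ is admissible, then $|\val\pi|\le C^SN^{m-\eps S/1000}$.}

\head{Proof of Lemma 3}
Cut every ladder of $\pi$ into at most three ladders, called {\it pieces}, so that its first and last chords are pieces. Order the strands of the pieces as in Lemma 2, and let $P$ be the number of peaks. With private labels, Lemma 2 gives $|\val\pi|\le C^SN^{-\eps P}$. This suffices if $P\ge S/1000$.

Otherwise consider the graph whose vertices are the pieces, with an edge for each pair of neighbouring strands and a boundary edge at each end of a segment. It is $4$-regular, and by (A1) it has no loops. By (A2), two pieces joined by several edges lie in one ladder, unless one of them is a chord $\{t-1,t+1\}$. Such a chord spans a peak, so there are at most $2P$ of them.

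Each vertex carries a tensor $\sum_\alpha Y(\alpha)\otimes Y'(\alpha)$ with four legs. Regard it as a map from some legs to the others. By \eqref{bdd} and the Cauchy--Schwarz inequality, its norm is at most $C$ if the legs split as $2+2$. It is at most $Cv$ for $1+3$, and at most $Cv\sqrt N$ for $0+4$. For an acyclic orientation, $\val\pi$ is a matrix element of a composition of such maps, so it is bounded by $C^S$ times the product of their norms.

Direct the boundary edges inwards at left ends and outwards at right ends. Direct the other edges by the order in which the pieces first appear. There is no source. At a sink the $+$ strand is followed by a $-$ strand, so there are at most $P$ sinks.

Call a vertex {\it balanced} if its in-degree is $2$. Among the acyclic orientations with these boundary edges, no source and at most $P$ sinks, choose one with the most unbalanced vertices. Suppose a balanced vertex $u$ has edges to two distinct vertices, and let $u'$ be the earlier one in a linear order compatible with the orientation. Reversing the edge $uu'$ creates no cycle. If $u'$ were balanced, this would create two more unbalanced vertices and no source or sink. Hence $u'$ is unbalanced.

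Call a vertex {\it good} if it is unbalanced, has a boundary edge, or is a chord $\{t-1,t+1\}$. From a vertex that is not good, either a double edge leads on within the same ladder, or an edge leads to a good vertex. So every vertex is within distance $3$ of a good one. A ball of radius $3$ has at most $53$ vertices. Thus at least $S/53-2m-2P$ vertices are unbalanced, and
$$|\val\pi|\le C^SN^{P/2}v^{S/53-2m-2P}\le C^SN^{m+3P/2-S/318}.$$
For $P<S/1000$ this gives the claim. \done

There may be about $S^S$ admissible pairings, so Lemma 3 cannot be summed when $S$ is near $N^{1/3}$. Instead we reveal a pairing in stages. We stop as soon as enough peaks are visible and sum over everything else in Fock space.

\head{Lemma 4}
{\it There is $c_1=c_1(\eps)>0$ such that for every class, the sum of $\val\pi$ over its admissible pairings is at most $N^{7m-c_1S}$ in modulus.}

\head{Proof of Lemma 4}
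Put
$$q=\lceil N^{\eps/20}\rceil,\quad J=\lceil20/\eps\rceil,\quad\theta_J=\frac\eps{4000},\quad\theta_{j-1}=\frac{\eps\theta_j}{20},\quad B=\Bigl\lceil\frac{420}{\eps\theta_1}\Bigr\rceil .$$
Cut the segments into $m'\le m+2S/B$ {\it blocks} of at most $B$ consecutive slots. Name the blocks by distinct strings of $J$ digits in base $q$. A {\it group of level $j$} is the set of blocks with given first $j$ digits.

For a pairing $\pi$ and a slot $p$, let $h_j(p)$ be the group of level $j$ that contains the partner of $p$. A {\it break} of $h_j$ is a pair of consecutive slots of one block at which $h_j$ differs. Let $n_j$ be the number of breaks, so $n_0=0$. We stop at the first $j\ge1$ with $n_j\ge\theta_jS$. Since $h_j$ determines $h_0,\dots,h_{j-1}$, it also determines whether we stop at $j$.

\medskip\noindent{\it Pairings that never stop.} Here $h_J$ has fewer than $\theta_JS$ breaks, so there are at most $4^SN^{\theta_JS+m'}$ choices for it. It gives the block of every partner, which leaves at most $(2B)^{2S}$ pairings. By Lemma 3 the total is at most $C^SN^{2m-\eps S/2000}$.

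\medskip\noindent{\it Pairings that stop at $j$ with $n_j=n$.} We have $n_{j-1}\le\eps n/20$. Choosing first $h_{j-1}$ and then the next digit, we see that the number of functions $h_j$ is at most
$$C^SN^{n_{j-1}+m'}q^{n+m'}\le C^SN^{\eps n/10+2m'}.$$
Fix $h_j$. For each slot paired within its own group, fix whether its partner is earlier or later in the original order ($4^S$ choices). Fix also the partners of the first and last slots of every block ($N^{2m'}$ choices). The last data decide (A3), and they decide (A1) and (A2) at the junctions between blocks. We discard the choices that violate these conditions. What remains is a class with some prescribed signs: we add to the label of $p$ its own group and $h_j(p)$, and we give the prescribed pairs private labels.

Now order the groups uniformly at random, keeping the original order within each group. All signs are then determined. At a break the two signs differ with probability $1/3$ or $1/2$. So some order has at least $n/3$ changes of sign within blocks, and therefore at least $n/6-m'/2$ peaks. Fix this order.

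Apply \eqref{merge}. A term is empty if $\J$ contains a junction between blocks. Otherwise the runs lie inside blocks, and all slots of a run have the same sign, or again the term is empty. So every peak is still a peak between runs. Sum over the matrix indices at the cuts ($N^{2m'}$ choices), and apply Lemma 2 with the blocks as segments. Altogether these pairings contribute at most
$$C^SN^{7m'+\eps n/10-\eps n/6}\le C^SN^{7m-\eps\theta_1S/30},$$
because $n\ge\theta_1S$. Summing over $j$ and $n$, and absorbing $C^S$, proves the lemma. \done

\section{Traces of High Degree}

Put
$$\Lambda=(\log N)^{9/20},\qquad\omega=N^{-1/3}\Lambda,\qquad n_*=\lfloor N^{1/3}(\log N)^{3/5}\rfloor,\qquad D=\lceil28/c_1\rceil .$$
The estimates below remain valid if $K$ and $n_*$ are increased by bounded factors. The spectral parameter is
\begin{equation}\label{dom}
w=(\sigma N)^{-1/3}\zeta,\qquad{\rm Re}\,\zeta\ge\Lambda/2,\quad|\zeta|\le(\log N)^2 .
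\end{equation}

We first define the shift. A {\it head} is a pairing of a nonempty word such that no chord joins neighbours, the first and last positions are not paired, and there are at most $D$ maximal ladders, each with fewer than $K$ chords. There are at most $CK^D$ heads. For $2\le l\le DK$ let $T_l(w)$ be the sum of the matrices given by the heads of length $2l$.

Cut the ladders of a head into pieces as in Lemma 3. The first $-$ strand is preceded by a $+$ strand which is not its partner. So Lemma 1, used with $v(X)$ in place of $v$, gives
\begin{equation}\label{headbd}
\|T_l(w)\|\le CK^Dv(X)^2,\qquad|w|\le1/K .
\end{equation}
Define
\begin{equation}\label{delta}
\delta=\frac1\tau\sum_{l=2}^{DK}\tr\bigl(VT_l(0)\bigr).
\end{equation}
This number is real, because the set of heads is invariant under reversal. By \eqref{headbd} it obeys the bound in Theorem 1.

Next put
$$\lambda(w)=\lambda_*+\delta+\frac\sigma\tau w^2,\qquad\Delta_w=\lambda(w)I-A_0-\Phi(Z_w)-Z_w^{-1}.$$
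By (i), the terms linear in $w$ cancel and
\begin{equation}\label{Del}
\Delta_w=\delta I+w^2\Bigl(\frac\sigma\tau I-UVZ^{-1}\Bigr)+O(|w|^3),\qquad\tr(V\Delta_w)=\tau\delta+O(|w|^3).
\end{equation}
Define polynomials in $W$ by $Q_{-1}=0$, $Q_0=Z_w$ and
\begin{equation}\label{rec}
Q_n=Z_wWQ_{n-1}-Z_w\bigl(\Phi(Z_w)+\Delta_w\bigr)Q_{n-2}.
\end{equation}
Expanding the recursion shows that $Q_n(w)^*=Q_n(\bar w)$. Finally, put
$$R(\zeta)=\nu^{-1}\Bigl(\sum_{n=0}^{n_*}\Tr Q_n(w)-\Tr Z\Bigr).$$

Let $\widetilde R$ be the same quantity for GOE ($\beta=1$) or GUE ($\beta=2$) of order $\lfloor N/\sigma^2\rfloor$, formed with the same $K,D,n_*$. These ensembles satisfy our conditions with $Z=V=I$. From now on the constants may also depend on the number $k$ of traces.

\head{Lemma 5}
{\it Uniformly in the domain \eqref{dom}:

a) $\E\|Q_n(w)\|_2^2\le\exp\bigl(-c(\log N)^{21/20}\bigr)$ for $n=n_*,\,n_*+1$;

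b) for fixed $k$, $\ |\E\prod_{j=1}^kR(\zeta_j)|\le N^{o(1)}$ and}
$$\E\prod_{j=1}^kR(\zeta_j)=\E\prod_{j=1}^k\widetilde R(\zeta_j)+O(N^{-c}).$$

To prove this we expand
\begin{equation}\label{mom}
{\cal M}({\bf n})=\E\prod_{j=1}^k\Tr\bigl(B_jQ_{n_j}(w_j)\bigr),\qquad1\le n_j\le n_*+1,\quad\|B_j\|\le1 .
\end{equation}
We call $B_j$ the {\it root} of the $j$-th trace. In Wick's formula a chord between neighbouring positions gives $\Phi(Z_w)$, which cancels against the same term in \eqref{rec}. Hence ${\cal M}({\bf n})$ is a sum over the following configurations on $k$ words of lengths $n_j$. Some disjoint pairs of neighbouring positions are replaced by the {\it mark} $-\Delta_w$. The other positions are paired, and no chord joins neighbours.

Call a maximal ladder {\it long} if it has at least $K$ chords. A {\it tadpole} is a long nested ladder within one word, its {\it stem}, together with the interval it encloses, provided that this interval is a head or a single mark. Different tadpoles are disjoint. Put $T_1(w)=-\Delta_w$. The sum of all tadpoles that occupy $2r$ given positions is the matrix
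\begin{equation}
\Theta_r=\sum_{l=1}^{\min(DK,\,r-K)}\Phi\,\T_{w,w}^{\,r-l-1}\bigl(Z_wT_l(w)Z_w\bigr).
\end{equation}
We perform this sum and regard $\Theta_r$ as a second kind of mark. Below, $|w|$ stands for $\max_j|w_j|$.

\head{Lemma 6}
{\it a) Consider a ladder with $r\ge K$ chords between words with parameters $w_i,w_j$. As a tensor with four indices it equals
\begin{equation}\label{long}
\mu^{r-1}N^{-1}\,U'\otimes U''+{\rm error},\qquad\mu=1-\sigma(w_i+w_j)+O(|w|^2).
\end{equation}
The matrices $U',U''$ join the two strands at the two ends of the ladder. They do not depend on $r$ and equal $U+O(K|w|)$ in operator norm. The entries of the error are at most $C(1-\gamma/2)^r$. For a twisted ladder in the complex case the main term is absent.

b) $\|\Delta_w\|+\sum_{r\le n_*}e^{\omega r/4}\|\Theta_r\|\le N^{-1/3-\eps}$.}

\head{Proof of Lemma 6}
A nested ladder is the tensor of the map $\Phi\T_{w_i,w_j}^{r-1}$. In the real case so is a twisted one. The map $\T_{w_i,w_j}$ differs from $\T$ by $O(|w|)$ in both norms. By (iii) and analytic perturbation theory, it has a simple eigenvalue $\mu$ near $1$ with a projection $\Pi$ of rank one, and
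$$\|\T_{w_i,w_j}^r(M)-\mu^r\Pi(M)\|_2\le C(1-\gamma/2)^r\|M\|_2 .$$
The first-order term of $\mu$ is $-w_i\tr(UVUZ)-w_j\tr(UZUV)=-\sigma(w_i+w_j)$.

Write $\Pi(M)=\tr(U''M)V'$ with $V'=\Pi(V)$. We have $\Pi=\mu^{-K}\T^K_{w_i,w_j}+O(N^{-150})$. With respect to the operator norm, $\T_{w_i,w_j}^K-\T^K=O(K|w|)$. The same holds for the maps dual under the trace, since the dual of $\T$ is positive and fixes $U$. Hence $V'=V+O(K|w|)$ and $U''=U+O(K|w|)$, and we take $U'=\Phi(V')$. For twisted ladders in the complex case, perturb (v) in the same way. This proves a). Note that $|\mu|\le e^{-\omega/2}$ by \eqref{dom}.

By \eqref{headbd} and \eqref{Del}, $\|T_l(w)\|\le v^2(\log N)^C$ for all $l\ge1$. This bounds $\Delta_w$, and it bounds $\Theta_r$ for $r<K+DK$. For larger $r$ all values of $l$ occur. Since $ZUZ=V$, part a) gives
$$\Theta_r=\mu^r\,U'\Bigl(\sum_{l=1}^{DK}\tr\bigl(VT_l(w)\bigr)+O\bigl(|w|v^2(\log N)^C\bigr)\Bigr)+O\bigl(N^{-100}(1-\gamma/2)^{r-K-DK}\bigr).$$
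By \eqref{headbd} and Cauchy's estimate, replacing $T_l(w)$ by $T_l(0)$ for $l\ge2$ changes the sum by $O(|w|v^2(\log N)^C)$. By \eqref{delta} and \eqref{Del}, the resulting sum is $O(|w|^3)$. Since $n_*|w|\le(\log N)^3$ and $v^2=N^{-1/3-2\eps}$, part b) follows. \done

The {\it skeleton} of a configuration records the following data:
\begin{itemize}
\item the $E$ long ladders that are not stems, with their positions and types;
\item the marks $-\Delta_w$ and $\Theta_r$;
\item the $2S$ strands of the remaining maximal ladders, but not their pairing.
\end{itemize}
The strands in the last item are our slots, and maximal sequences of consecutive slots are our segments. Given the skeleton, we must sum over the admissible pairings of the slots that create no further tadpole. The forbidden pairs in (A3) are those that would prolong a long ladder or a stem.

Replace each long ladder either by the main term of \eqref{long}, or by one of the $N^4$ products of matrix units into which its error expands. Either way the ladder becomes a scalar times $N^{-1}$ times one bounded matrix at each end. The product of the $k$ traces then breaks into a product of new traces, called {\it faces}. A face is a cyclic product of slots, ends of long ladders, roots, marks and matrices $Z_w$, some of them transposed.

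If a face $f$ contains $e(f)$ ends, $\rho(f)$ roots and $\iota(f)$ marks, its {\it degree} is
$$d(f)=e(f)+2\rho(f)+\iota(f).$$
It contains at most $d(f)$ segments. Call it {\it regular} if it has degree $3$, no slots and no marks, and {\it exceptional} otherwise. Let $F_0$ and $F_1$ be the numbers of regular and exceptional faces, let $d$ be the total degree of the exceptional ones, and put $\bar E=E+k$. Every face contains an end or a root, so $F_0+F_1\le2\bar E$.

\head{Lemma 7}
{\it Fix a skeleton. Put any matrices of norm at most $C$ at the ends and roots, and any matrices of norm at most $N^{-1/3-\eps}$ at the marks. Multiply each face by $N^{-(e(f)+2\rho(f))/3}$. The product of the faces, summed over the allowed pairings of the slots, is at most}
\begin{equation}\label{faces}
C^{F_0+d+S}\,\bar E^{F_1}N^{-c(d+S)}\qquad\text{\it in modulus.}
\end{equation}

\head{Proof of Lemma 7}
Rescale the marks to have norm at most $1$. Each face then carries the factor $N^{-d(f)/3-\eps\iota(f)}$, and a regular face contributes at most $C$. Call a face {\it closed} if its slots are paired among themselves, and {\it linked} otherwise.

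A face of degree $1$ is the interval enclosed by a nested ladder. So the absence of further tadpoles means that a face of degree $1$ with at most $2D$ slots is linked. We prove two bounds and combine them.

\medskip\noindent{\it First bound.} Fix the set of closed faces ($2^{F_1}$ choices). The sum splits into one factor for each closed face and one factor for all the linked faces.

In each linked face, fix the first slot whose partner lies in another face, and fix that partner. There are at most $C^S(2S)^{F_1}$ choices. Give these pairs private labels. The earlier slots of the face must be paired within it. Once we fix which later slots are their partners, and the types ($C^S$ choices), this is a condition on labels. Remove (A1) and (A3) by inclusion--exclusion, which only prescribes further pairs. Remove (A2) by \eqref{merge}. We obtain $C^S$ classes of pairings of runs.

Order the linked faces arbitrarily. Read each one cyclically, starting at the run that contains its chosen slot, and fix the signs. The label of this run is private and its partner lies in another face. By Lemma 1a) and c), the face is therefore an operator of norm at most $v\sqrt N=N^{1/3-\eps}$, up to constants whose product over all faces is $C^{d+S}$. With its normalizing factor, a linked face contributes $N^{(1-d(f))/3-\eps}\le N^{-\eps d(f)}$.

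For a closed face, the same steps with Lemma 1a) alone bound the sum by $N$, up to such constants. This gives $N^{-\eps d(f)/3}$ if $d(f)\ge4$, or if $d(f)=3$ and there is a mark. It remains to treat the closed exceptional faces with $d(f)\le2$, or with $d(f)=3$ and no mark.

Such a face has slots. Otherwise it would have one of the following forms, each of which is excluded:
\begin{itemize}
\item one end alone, which is a chord between neighbours;
\item two ends, or an end and a mark $\Theta_r$, which contradicts the maximality of ladders;
\item an end and a mark $-\Delta_w$, which is a tadpole;
\item a root alone, which means $n_j=0$.
\end{itemize}
If the face has more than $2D$ slots, we apply Lemma 4 to its at most three segments and sum over their boundary indices. This bounds it by $CN^{27-c_1D}\le CN^{-1}$.

If it has at most $2D$ slots, then $d(f)\ge2$ and there are boundedly many pairings. Take one and cut its ladders into pieces as in Lemma 3. Suppose the pairing of their strands around the face were non-crossing. Then there would be two different gaps between consecutive strands, each flanked by the two ends of one chord. By (A1) such a gap is not empty, and by (A3) it is not a single end. So each of the two gaps contains a mark or has degree at least $2$. This is impossible for the faces under consideration.

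Hence there is a crossing. Cut the face open, and contract consecutive paired strands into bounded matrices as long as possible. Some strands remain, and the first $-$ strand follows a $+$ strand which is not its partner. By Lemma 1a) and b) the face is at most $CNv^2$. It contributes $CN^{1-d(f)/3}v^2\le CN^{-2\eps}$.

Finally, $(2S+1)^{F_1}\le\bar E^{F_1}\exp\bigl((2S+1)F_1/\bar E\bigr)\le C^{S+1}\bar E^{F_1}$. So the whole sum is at most
\begin{equation}\label{b1}
C^{F_0+d+S}\bar E^{F_1}N^{-\eps d/3}.
\end{equation}

\noindent{\it Second bound.} Remove the condition that certain faces be linked by inclusion--exclusion. In each of at most $2^{F_1}$ terms some faces are required to be closed, which is a condition on labels. Fix the types, sum over the boundary indices of the at most $d$ segments, and apply Lemma 4. This bounds the whole sum by
\begin{equation}\label{b2}
C^{F_0+d+S}N^{10d-c_1S}.
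\end{equation}
The geometric mean of \eqref{b1} and \eqref{b2}, with weight $\eps/100$ on the latter, gives \eqref{faces}. \done

\head{Proof of Lemma 5}
We count the skeletons by comparison with a Wigner matrix. Suppose the $j$-th word contains $e_j$ long strands. Let $G$ be a GOE matrix of order $\bar E$ with off-diagonal variance $1$. Sum over all pairings and types of the long strands, and let $F$ denote the number of faces. Wick's formula gives
$$\sum\bar E^{F}=\E\prod_{j=1}^k\Tr G^{e_j}\le\bar E^k\,\E\|G\|^{2E}\le C^{\bar E}\bar E^{E}.$$
So at most $C^{\bar E}\bar E^{E-F}$ choices have $F$ faces.

The lengths of the long ladders can be chosen in at most $(Cn_*)^E/E!\le C^{\bar E}(n_*/\bar E)^E$ ways. Including their factors $N^{-1}$, the long ladders thus contribute
$$C^{\bar E}\,\bar E^{-F_0-F_1}\,(\log N)^{3E/5}\,N^{-2E/3}.$$
The factor $N^{-2E/3}$, multiplied by $N^{-2k/3}$, is exactly the normalization used in Lemma 7. The order of the strands, marks and slots in the words, and the lengths of the slots, account for at most $C^{\bar E+d+S}K^{2S}$ choices. The lengths of the marks are summed by Lemma 6b).

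We may also insert the weight $e^{\omega|{\bf n}|/8}$, where $|{\bf n}|=\sum n_j$. On a long ladder it is absorbed by $|\mu|^r\le e^{-\omega r/2}$. On the marks it is covered by Lemma 6b), and on a slot it is bounded. The error terms of one ladder have total weight at most $N^{-100}$.

Now $2E\le3F_0+d$, $F_1\le d$ and $\bar E\ge F_0/2$. By Lemma 7, the skeletons with given $F_0,d,S$ contribute at most
\begin{equation}\label{tot}
C\Bigl(\frac{C(\log N)^{9/10}}{\max(F_0,1)}\Bigr)^{F_0}\bigl(CK^2N^{-c}\bigr)^{d+S}
\end{equation}
to $N^{-2k/3}\sum_{\bf n}e^{\omega|{\bf n}|/8}|{\cal M}({\bf n})|$. The sum of the first factor over $F_0$ is at most $\exp(C(\log N)^{9/10})=N^{o(1)}$.

Let ${\cal M}_0({\bf n})$ be the part of ${\cal M}({\bf n})$ in which all faces are regular and all ladders are replaced by their main terms. We have shown that
\begin{equation}\label{main}
\sum_{\bf n}e^{\omega|{\bf n}|/8}|{\cal M}_0({\bf n})|\le N^{2k/3+o(1)},\qquad\sum_{\bf n}e^{\omega|{\bf n}|/8}|{\cal M}({\bf n})-{\cal M}_0({\bf n})|\le N^{2k/3-c}.
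\end{equation}
Take $k=2$, $w_2=\bar w_1$, and let $B_1=B_2^*$ run over the matrix units. This gives $\E\|Q_n\|_2^2\le N^4e^{-\omega n/4}$, and a) follows.

For b) take $B_j=I$. The term $n=0$ of $R(\zeta)$ equals $-wN\tau/\nu=-\zeta$, and the same holds for $\widetilde R$. So it suffices to treat the terms with all $n_j\ge1$. The bound $N^{o(1)}$ follows from \eqref{main}.

In ${\cal M}_0$ there are $k$ faces with one root and one end, and $F_3$ faces with three ends, where $3F_3+k=2E$. Up to factors $1+O(K|w|)$, their values are
$$\Tr(UZ^2)=N\tau\qquad\text{and}\qquad\Tr\bigl((UZ)^3\bigr)=N\sigma .$$
Put $N'=N/\sigma^2$. Then $\mu^{r-1}=\exp\bigl(-(\zeta_i+\zeta_j)r/N'^{1/3}\bigr)(1+O(N^{-1/4}))$, and
$$\nu^{-k}N^{-E}(N\sigma)^{F_3}(N\tau)^k=N'^{-E/3}.$$
The relative error of one term is at most $C^EN^{-1/4}$, and \eqref{tot} allows for the factor $C^E$. Therefore
\begin{equation}\label{univ}
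\nu^{-k}\sum_{1\le n_j\le n_*}{\cal M}({\bf n})=\sum N'^{-E/3}\prod_{\rm ladders}\exp\Bigl(-\frac{(\zeta_i+\zeta_j)r}{N'^{1/3}}\Bigr)+O(N^{-c}).
\end{equation}
The sum on the right runs over the skeletons with regular faces and $1\le n_j\le n_*$, with nested ladders only if $\beta=2$. This set depends only on $k,\beta,K,n_*$.

Formula \eqref{univ} also holds for the reference ensemble, with $\lfloor N'\rfloor$ in place of $N'$. The rounding again changes each term by a relative error of at most $C^EN^{-1/4}$. This proves b). \done

\section{Proof of Theorem 1}

Consider the pencil $L_w(z)=Z_w^{-1}-zW+z^2(\Phi(Z_w)+\Delta_w)$. We have $L_w(1)=\lambda(w)I-X$, and \eqref{rec} gives
\begin{equation}\label{pencil}
L_w(z)\sum_{n=0}^{n_*}z^nQ_n=I-z^{n_*+1}Z_w^{-1}Q_{n_*+1}+z^{n_*+2}\bigl(\Phi(Z_w)+\Delta_w\bigr)Q_{n_*}.
\end{equation}
Note also that $\nu(\lambda(w)-\lambda_*-\delta)=\zeta^2$.

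\head{Corollary 1}
{\it The event $\G=\{y_1<\Lambda^2/4\}$ has probability at least $1-\exp(-c(\log N)^{21/20})$.}
\medskip

To see this, take $\zeta=\Lambda/2$. By Lemma 5a) and Markov's inequality, with the stated probability the right side of \eqref{pencil} is invertible for all $z\in[0,1]$. Then so is the Hermitian matrix $L_w(z)$. It is positive definite at $z=0$, and hence also at $z=1$.

\head{Corollary 2}
{\it For all $t_1,\dots,t_k>0$,}
\begin{equation}\label{lap}
\E\,{\bf 1}_\G\prod_{j=1}^k\sum_ie^{t_jy_i}\ \longrightarrow\ \E\prod_{j=1}^k\sum_ie^{t_j{\mathfrak a}_i}.
\end{equation}

For the proof put $\zeta=\Lambda+is$ and
$${\cal I}(t)=\frac1{2\pi i}\int_{|s|\le\log N}e^{t\zeta^2}R(\zeta)\,d(\zeta^2).$$
On this contour $|e^{t\zeta^2}|\le e^{t\Lambda^2}=N^{o(1)}$. By Lemma 5b), all absolute moments of ${\cal I}(t)$ are at most $N^{o(1)}$. Moreover $\E\prod{\cal I}(t_j)$ differs by $o(1)$ from the same quantity for the reference ensemble.

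On $\G$ we have $|\zeta^2-y_i|\ge1$ for all real $s$ and all $i$. So \eqref{pencil} with $z=1$ gives
$$\Bigl|R(\zeta)+\nu^{-1}\Tr Z-\sum_i\frac1{\zeta^2-y_i}\Bigr|\le CN\bigl(\|Q_{n_*}\|+\|Q_{n_*+1}\|\bigr).$$
Integrate against $e^{t\zeta^2}d(\zeta^2)/2\pi i$ over the whole parabola $\{\zeta^2:s\in{\mathbb R}\}$. The constant gives zero and the sum gives $\sum e^{ty_i}$. For both, the part with $|s|>\log N$ is smaller than any power of $N$.

By Lemma 5a) and Corollary 1, the difference ${\cal I}(t)-{\bf 1}_\G\sum e^{ty_i}$ is therefore smaller than any power of $N$ in $L^2$. Both terms have polynomially bounded moments. Hence the left side of \eqref{lap} equals $\E\prod{\cal I}(t_j)+o(1)$.

The same argument applies to the reference ensemble. There $\nu\delta\to0$, since $v(X)^2=O(1/N)$, and the limit is given by \eqref{goe}. This proves Corollary 2.
\medskip

We conclude as in \cite[Lemma 2]{So2}. Formula \eqref{lap} says that the Laplace transforms of the moment measures of ${\bf 1}_\G\sum\delta_{y_i}$ converge on $(0,\infty)^k$. So these measures, weighted by the exponential of the sum of the coordinates, converge weakly. It follows that the joint moments of the numbers of points in half-lines $(x_j,\infty)$ converge to those of the Airy$_\beta$ process.

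The limiting counts have exponential moments. For $\beta=2$ this holds because the process is determinantal with a kernel of trace class on half-lines. For $\beta=1$ it follows from the case $\beta=2$, since GUE is obtained by keeping every second point in the union of two independent GOE spectra \cite{FR}. So the counts converge jointly in law. This is the joint convergence of $y_1,y_2,\dots$, because ${\bf P}(\G)\to1$. \done

\section{Proof of Theorem 2}

Here $k$ and $m$ again denote the order of the interaction and the number of particles. Put $d_j=\binom\ell j$. Normalize $h$ so that $\E h_{IJ}h_{I'J'}=\delta_{IJ'}\delta_{JI'}+(2-\beta)\delta_{II'}\delta_{JJ'}$. Then $\E HMH=\Phi_1(M)+(2-\beta)\Phi_2(M)$, where
$$\Phi_1(M)=\sum_{I,J}\psi_I^*\psi_JM\psi_J^*\psi_I,\qquad\Phi_2(M)=\sum_{I,J}\psi_I^*\psi_JM\psi_I^*\psi_J .$$
For $\beta=2$ we also have $\E HMH^t=\Phi_2(M)$.

The spectrum of $\Phi_1$ was found in \cite{BRW}; we recall a derivation. Put $\partial M=\sum_i\psi_iM\psi_i^*$, so that $\Phi_1=(k!)^{-2}(\partial^*)^k\partial^k$. On operators of the $n$-particle space, the anticommutation relations give $\partial\partial^*-\partial^*\partial=\ell-2n$. Hence the operators of the $m$-particle space split orthogonally into the spaces $(\partial^*)^{m-j}{\cal K}_j$, $0\le j\le m$, where ${\cal K}_j$ is the kernel of $\partial$ at level $j$. On the $j$-th space $\Phi_1$ has the eigenvalue
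\begin{equation}\label{eig}
\chi_j=\binom{m-j}k\binom{\ell-m+k-j}k .
\end{equation}
The space with $j=0$ is spanned by $I$, and $\chi_j/\chi_0\le(m-k)/m$ for $j\ge1$.

For $I\ne J$ we have $(\psi_I^*\psi_J)^2=0$. Thus $\Phi_2(I)=\binom mkI$, and $\E H^2$ is a scalar that is at least $\chi_0$. So (i) and (ii) hold with $Z=V=I$.

The map ${\cal V}x=\binom mk^{-1/2}\sum_Ie_I\otimes\psi_Ix$ is an isometry, and $H=\binom mk{\cal V}^*(h\otimes I){\cal V}$. Hence $\Phi_2$ is $\binom mk^2$ times a compression of the partial transposition. Its norm with respect to $\|\cdot\|_2$ is at most
$$\binom mk^2=\chi_0\,\frac{d_{m-k}}N\le\chi_0\,\frac{d_{m-k}}{d_k}.$$
If $d_{m-k}/d_k\to0$, then $k>m/2$, and conditions (iii) and (v) follow.

The numbers $\Tr(\psi_I^*\psi_JM)$ are, up to signs, the entries of $\partial^{m-k}M/(m-k)!$. Using \eqref{eig} with $m-k$ in place of $k$, we get
$$v(X)^2\le\frac2{\chi_0}\binom mk\binom{\ell-k}{m-k}=\frac{2d_{m-k}}{d_k}.$$
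So the hypothesis of a) gives (iv) with a smaller $\eps$. Theorem 1 proves a) with $c_N=2+\delta$.

For fixed $m$ and $k$, the ratio $d_k/d_{m-k}$ is of order $N^{(2k-m)/m}$. Thus a) applies when $3k>2m$.

Suppose now that $3k\le2m$. The matrix $X$ is a linear function of a standard Gaussian vector $g$ of dimension $p\le d_k^2=O(N^{4/3})$, and $p\to\infty$. So $\lambda_1=|g|\,\xi$, where $\xi$ is independent of $|g|$. If $2N^{2/3}(\lambda_1/c_N-1)$ converged in law to $F_\beta$, then so would
$$2N^{2/3}\log\frac{|g|}{\sqrt p}+2N^{2/3}\log\frac{\xi\sqrt p}{c_N}.$$
The two terms are independent. The first is asymptotically normal with variance $2N^{4/3}/p\ge c$.

If this variance is unbounded, the sum is not tight. Otherwise $F_\beta$ has a non-degenerate Gaussian convolution factor, and so $F_\beta(-x)\ge e^{-Cx^2}$ for large $x$. This contradicts the asymptotics $\log F_\beta(-x)\sim-\beta x^3/24$ (\cite{RRV}), and b) follows. \done

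\end{document}
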